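\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Mlt}{Mlt}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bZ}{\mathbf{Z}}

\title{Finite simple automorphic loops are groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite simple automorphic loop is a group. We also prove that the associator subloop of every finite automorphic loop is solvable, and that the theorems of Lagrange and Cauchy hold in all finite automorphic loops. The main idea is to study the translation by an involution inside the multiplication group of a minimal counterexample. The classification of finite simple groups then leads to a contradiction.
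\end{abstract}

\maketitle

\section{Introduction}

A \emph{loop} is a set $Q$ with a binary operation and a neutral element $1$ in which all \emph{translations} $R_a:y\mapsto ya$ and $L_a:y\mapsto ay$ are bijective. The group $\Mlt(Q)$ generated by the translations is the \emph{multiplication group}, and the stabilizer $\Inn(Q)$ of $1$ in it is the \emph{inner mapping group}. The \emph{normal} subloops of $Q$ are the blocks of $\Mlt(Q)$ that contain $1$, so $Q$ is \emph{simple} exactly when $\Mlt(Q)$ is primitive \cite{Albert}. We call $Q$ \emph{solvable} if it has a subnormal series whose factors are abelian groups. The \emph{associator subloop} $A(Q)$ is the smallest normal subloop for which $Q/A(Q)$ is a group. See \cite{Bruck} for background.

Following Bruck and Paige \cite{BP}, one calls $Q$ \emph{automorphic} if $\Inn(Q)\leq\Aut(Q)$. Such loops are power-associative, and they form a variety containing all groups. The central question about them has been the following \cite{JKNV,GKN,KKPV}.

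\begin{problem}\label{prb:simple}
Is there a finite simple automorphic loop which is not a group?
\end{problem}

Grishkov, Kinyon and Nagy \cite{GKN} proved that finite commutative automorphic loops and automorphic loops of $2$-power order are solvable. Kinyon, Kunen, Phillips and Vojt\v{e}chovsk\'y \cite{KKPV} proved the same for automorphic loops of odd order. They also showed that the multiplication group of an example for Problem \ref{prb:simple} must be of almost simple, diagonal or product type. Computer searches have excluded examples of order less than $2500$ \cite{JKNV}, and later of order less than $4096$ (see \cite{Voj}). Our main result settles the problem.

\begin{theorem}\label{thm:main}
Every finite simple automorphic loop is a group.
\end{theorem}

From this we derive a solvability theorem that needs no assumption on commutativity or on the order.

\begin{theorem}\label{thm:assoc}
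The associator subloop of a finite automorphic loop is solvable.
\end{theorem}

Thus every finite automorphic loop is an extension of a solvable loop by a group. If the loop is commutative then this group is abelian, so Theorem \ref{thm:assoc} contains the main theorem of \cite{GKN}. Parts (i) and (ii) of the next result were known for commutative loops \cite{JKV} and for loops of odd order \cite{KKPV}.

\begin{corollary}\label{cor:lagrange}
Let $Q$ be a finite automorphic loop.
\begin{enumerate}
\item[(i)] The order of every subloop of $Q$ divides $|Q|$.
\item[(ii)] If a prime $p$ divides $|Q|$, then $Q$ has an element of order $p$.
\item[(iii)] If $|Q|$ has at most two prime divisors, or is not divisible by $4$, then $Q$ is solvable.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{thm:main} uses the classification of finite simple groups, the solvability theorems of \cite{GKN,KKPV} and, for a few small groups, the computation in \cite{JKNV}. We also take two ideas from these papers. One is to study the conjugacy class of the inversion map (\cite[\S2]{GKN}; see also \cite[\S7]{KKPV}). The other is that $R_x$ commutes with the inner mappings fixing $x$ \cite[\S4]{JKNV}.

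In the second section we show that the translation by an involution in a minimal counterexample is subject to strong restrictions. In the third we deduce, without the classification, that the multiplication group is almost simple. The fourth and fifth sections eliminate the possible socles, and the sixth proves Theorem \ref{thm:assoc} and Corollary \ref{cor:lagrange}.

\section{Fixed points and involutions}

Permutations act on the right and are written as exponents, and $[g,h]=g\inv g^h$. The inversion map $y\mapsto y\inv$ of an automorphic loop is denoted by $J$. We will use the following known results.

\begin{proposition}\label{prp:known}
Let $Q$ be a finite automorphic loop.
\begin{enumerate}
\item[(i)] $J$ is an antiautomorphism \cite{JKNV}. Hence it normalizes $\Mlt(Q)$ and centralizes $\Inn(Q)$.
\item[(ii)] If $Q$ is commutative \cite{GKN} or has odd order \cite{KKPV}, then $Q$ is solvable.
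\item[(iii)] If $Q$ is commutative of exponent $2$, then $|Q|$ is a power of $2$ \cite[Cor.~6.3]{JKV}.
\item[(iv)] If $Q$ is characteristically simple, or is a minimal normal subloop of a finite automorphic loop, then $Q$ is a direct product of isomorphic simple loops \cite[\S7]{KKPV}.
\item[(v)] If $Q$ is simple and $|Q|<2500$, then $Q$ is a group \cite{JKNV}.
\end{enumerate}
\end{proposition}

Throughout the paper we write $G=\Mlt(Q)$ and $H=\Inn(Q)$.

\begin{lemma}\label{lem:fix}
Let $Q$ be a finite automorphic loop, let $X\leq H$, let $F$ be the subloop of fixed points of $X$, and let $C=C_G(X)$.
\begin{enumerate}
\item[(i)] $R_y,L_y\in C$ for all $y\in F$. In particular, $C$ is transitive on $F$.
\item[(ii)] Elements of $H$ which are conjugate in $G$ are conjugate in $H$.
\item[(iii)] Let $C\cap H\leq Y_0\leq Y\leq C$. Then the orbits $N_0=1^{Y_0}$ and $N=1^Y$ are normal subloops of $F$, and $W=N/N_0$ has order $|Y:Y_0|$. The group $\Gamma$ induced by $Y$ on $W$ has $\Mlt(W)$ as a normal subgroup. The stabilizer $\Gamma_1$ is the image of $Y_0$, and it consists of automorphisms of $W$.
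\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $R_y^h=R_{y^h}$ and $L_y^h=L_{y^h}$ for $h\in\Aut(Q)$. If $u,u^g\in H$, then $u^g$ fixes $y=1^g$ and so commutes with $R_y$. Hence $gR_y\inv\in H$ conjugates $u$ to $u^g$, which is (ii).

For (iii), note that $N_0$ and $N$ are blocks of $C$ on $F$ with stabilizers $Y_0$ and $Y$. By (i) they are blocks of $\Mlt(F)$, and $Y$ contains $R_y$ and $L_y$ for $y\in N$. So $\Mlt(W)\leq\Gamma$. Every element of $Y_0$ has the form $hR_y$ with $h\in C\cap H$ and $y\in N_0$, and such an $R_y$ acts trivially on $W$. Thus $\Gamma_1\leq\Aut(W)$, and $\Gamma=\Gamma_1\Mlt(W)$ normalizes $\Mlt(W)$.
\end{proof}

\emph{From now until the end of Section \ref{sec:lie}, $Q$ is a counterexample to Theorem \ref{thm:main} of least order.} Then $G$ is primitive and $H$ is maximal in $G$. By Proposition \ref{prp:known}, $|Q|$ is even, $|Q|\geq2500$, and $Q$ is not commutative. In particular, $J$ is not an automorphism. Since $J\neq1$ fixes a point, it does not centralize the transitive group $G$, and so
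\[
C_G(J)=H\,.
\]
Setting $J_y=J^g$ whenever $1^g=y$, we obtain a $G$-equivariant bijection $y\mapsto J_y$ from $Q$ onto $J^G$. We have $(J_y)^J=J_{y\inv}$. Hence $y$ is an involution of $Q$ if and only if $JJ_y=[J,g]$ is an involution of $G$. As $|Q|$ is even, $J$ has a fixed point other than $1$, so $Q$ contains involutions.

For an involution $x\in Q$ we always write
\[
r=R_x\qquad\text{and}\qquad t=JJ_x=[J,r]\,.
\]
Thus $t$ is an involution in $H$, and $C_H(t)=C_H(J_x)$ is the stabilizer of $x$ in $H$. By Lemma \ref{lem:fix}(i), $r$ centralizes $C_H(t)$, and in particular $r\in C_G(t)$.

\begin{lemma}\label{lem:inv}
Let $x\in Q$ be an involution and let $C=C_G(t)$.
\begin{enumerate}
\item[(i)] For every $g\in G$, $[J,r^g]$ is conjugate to $t$, hence is an involution. In particular, no conjugate of $r$ lies in $H$.
\item[(ii)] The normal closure of $r$ in $C$ is abelian.
\item[(iii)] $r^J=rt$, and $r$ centralizes the subgroup $C_H(t)[C,J]$, whose index in $C$ is a power of $2$.
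\end{enumerate}
\end{lemma}

\begin{proof}
The translation $L_y$ sends the pair $(1,x)$ to $(y,yx)=(y,y^r)$. Therefore
\[
[J_y,r]=J_yJ_{yx}=t^{L_y}\qquad(y\in Q)\,.
\]
Since $[J,r^g]$ is conjugate to $[J^{g\inv},r]$, this gives (i).

If $c\in C$, then $t$ fixes $y=1^c$ and so commutes with $L_y$. Hence $[J^c,r]=t$ for all $c\in C$, and equivalently $[J,r^c]=t$ for all $c\in C$. The second equation says that $r^cr\inv\in C_H(t)$, so $r$ commutes with $r^c$. This proves (ii).

The first equation says that $r^{J^c}=rt$ for all $c\in C$. Thus $r$ is centralized by the elements $JJ^c$, which generate $[C,J]$. Apply Lemma \ref{lem:fix}(iii) with $X=\langle t\rangle$, $Y=C$ and $Y_0=C_H(t)[C,J]$. We have $(1^c)\inv=1^{c^J}$ and $c^J\in Y_0c$, so every element of $W$ is its own inverse. By Proposition \ref{prp:known}(i) and (iii), $W$ is commutative and $|W|=|C:Y_0|$ is a power of $2$.
\end{proof}

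\section{The multiplication group of a minimal counterexample}

Recall that a \emph{component} of a finite group is a quasisimple subnormal subgroup, and that a component either lies in a given normal subgroup or centralizes it \cite[\S6.5]{KS}. The next lemma is where the minimality of $Q$ is used.

\begin{lemma}\label{lem:comp}
Let $1\neq X\leq H$, let $C=C_G(X)$, and let $B$ be a $J$-invariant normal subgroup of $C$. Then $J$ centralizes every $J$-invariant component of $C/B$.
\end{lemma}

\begin{proof}
Let $K/B$ be such a component, and put $C_1=C\cap H$ and $Y=\langle K,C_1\rangle$. If $Y=BC_1$, then $J$ centralizes $Y/B$ and we are done. Otherwise choose a maximal subgroup $Y_0$ of $Y$ containing $BC_1$, and form $W$ and $\Gamma$ as in Lemma \ref{lem:fix}(iii). Then $\Gamma$ is primitive, and $|W|<|Q|$ because $X\neq1$. A characteristic subloop of $W$ is normal and $\Gamma_1$-invariant, hence a block of $\Gamma$. So $W$ is characteristically simple. By Proposition \ref{prp:known}(iv) and the minimality of $Q$, it is a group.

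The group $B$ acts trivially on $W$, while $K$ does not. So the image $\bar K$ of $K$ is a component of $\Gamma$, and it is normalized by the inversion map of $W$. The centralizer of $\Mlt(W)$ in $\Sym(W)$ is abelian, so $\bar K\leq\Mlt(W)$. Now $\Mlt(W)$ is the central product of the left and right regular representations of $W$, and $\bar K$ lies in one of them. Inversion interchanges the two. Hence $\bar K$ lies in their intersection, which is abelian, a contradiction.
\end{proof}

We also need an elementary fact about products of conjugacy classes. We identify a nonabelian simple group with its group of inner automorphisms.

\begin{lemma}\label{lem:prod}
Let $T$ be a nonabelian simple group and let $\alpha,\beta\in\Aut(T)$. If $(\alpha\beta^g)^2=1$ for all $g\in T$, then $\alpha=1$ or $\beta=1$.
\end{lemma}

\begin{proof}
For $a_1,a_2\in\alpha^T$ and $b\in\beta^T$ we have $a_1ba_1=b\inv=a_2ba_2$. So $(a_2\inv a_1)^b=a_2a_1\inv$ does not depend on $b$. Therefore the normal subgroups $\langle a_2\inv a_1\mid a_i\in\alpha^T\rangle$ and $\langle b_1b_2\inv\mid b_i\in\beta^T\rangle$ of $T$ commute. One of them is trivial, so $\alpha$ or $\beta$ centralizes $T$.
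\end{proof}

We will apply this when $J$ interchanges the coordinates of $T\times T$. In $\Aut(T\times T)=\Aut(T)\wr\langle J\rangle$ we then have
\begin{equation}\label{eqn:comm}
[J,(\alpha,\beta)]=(\beta\inv\alpha,\alpha\inv\beta)\qquad\text{and}\qquad
[J,(\alpha,\beta)J]=(\alpha\inv\beta,\beta\inv\alpha)\,.
\end{equation}

\begin{theorem}\label{thm:almost}
The group $G$ is almost simple.
\end{theorem}

\begin{proof}
Let $N$ be the socle of $G$. If $N$ were abelian, it would be regular. Then $C_N(J)=1$, and $|Q|=|N|$ would be odd. So $N$ is a transitive direct product of nonabelian simple groups, and $C_G(N)=1$.

Suppose that $J$ normalizes a simple factor $T$ of $N$. Since $G=NH$ and $H$ contains no nontrivial normal subgroup of $G$, we have $T\not\leq H$. If $T'$ were another factor, then Lemma \ref{lem:comp}, applied with $B=1$ and $X=C_{T'T'^J}(J)\neq1$, would give $T\leq C_G(J)=H$. Hence $N=T$, as desired.

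It remains to exclude the case in which $J$ normalizes no factor. Then $N=S\times S^J$ with $S=T_1\times\cdots\times T_m$ and each $T_i$ simple. We have $N\cap H=\{ss^J\mid s\in S\}$, so both $S$ and $S^J$ are regular. Identify $N_i=T_iT_i^J$ with $T_i\times T_i$, so that $J$ interchanges the coordinates. Let $a\in T_1$ be an involution. Then $[J,a]=aa^J$ is an involution, so $x=1^a$ is an involution of $Q$ with $t=aa^J$. We claim that
\begin{equation}\label{eqn:claim}
r=a\quad\text{or}\quad r=a^J\,.
\end{equation}

By Lemma \ref{lem:inv}(iii), $r$ centralizes $ss^J$ for every $s\in C_S(a)$. So $r$ normalizes each $N_i$, and for $i>1$ it acts on $N_i$ either trivially or as $J$. In the latter case Lemma \ref{lem:inv}(i) gives $[J,J^g]^2=1$, that is, $g^4=1$, for all $g\in T_i$. This is impossible, so $r$ centralizes $N_i$ for $i>1$. On $N_1$ it acts as $(\alpha,\beta)$ or as $(\alpha,\beta)J$, where $\alpha$ and $\beta$ centralize $E=C_{T_1}(a)$.

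In the first case, Lemma \ref{lem:inv}(i) and \eqref{eqn:comm} give $(\beta\inv\alpha^g)^2=1$ for all $g\in T_1$. By Lemma \ref{lem:prod}, $\alpha=1$ or $\beta=1$. Since $[J,r]=(a,a)$ and $C_G(N)=1$, we obtain \eqref{eqn:claim}.

In the second case, $\alpha\inv\beta=a$ by \eqref{eqn:comm}. The conjugate of $(\alpha,\beta)J$ by $(g,1)$ is $(g\inv\alpha,\beta g)J$. So Lemma \ref{lem:inv}(i) shows that the square of
\[
\alpha\inv g\beta g=\alpha\inv\beta\inv\cdot(\beta g)^2
\]
is trivial for all $g\in T_1$. The set of elements $(\beta g)^2$ is invariant under conjugation by $T_1$, and it is not $\{1\}$ because $T_1$ is nonabelian. Lemma \ref{lem:prod} gives $\alpha=\beta\inv$, and therefore $\beta^2=a$. By Lemma \ref{lem:inv}(iii), $r$ centralizes $[J,(c,1)]=(c,c\inv)$ for every $c\in E$. Hence $E$ is an elementary abelian $2$-group. The centralizer of $E$ in $T_1\langle\beta\rangle$ is then the abelian group $E\langle\beta\rangle$, whose only nontrivial square is $a$. It follows that $N_{T_1}(E)$ centralizes $a$, that is, $N_{T_1}(E)=E$. So $E$ is an abelian self-normalizing Sylow $2$-subgroup of $T_1$, contrary to Burnside's normal complement theorem. This proves \eqref{eqn:claim}.

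The same argument applies to every $T_i$. After interchanging some $T_i$ with $T_i^J$, we may assume that each $T_i$ contains an involution which is a right translation. The set of right translations is invariant under $N\cap H$, so $S$ is generated by right translations. Let $y\in Q$, choose $s\in S^J$ with $1^s=y$, and put $h=L_ys\inv\in H$. If $R_z\in S$, then
\[
z^{L_y}=yz=1^{sR_z}=1^{R_zs}=z^s\,.
\]
So $h$ fixes $z$ and commutes with $R_z$. Thus $h$ centralizes the transitive group $S$ and fixes $1$, whence $h=1$. The left translations of $Q$ therefore form the group $S^J$, and $Q$ is associative. This is a contradiction.
\end{proof}

\section{Alternating and sporadic groups}

Let $T$ be the socle of $G$. Suppose that $J$ acts on $T$, and hence on $G$, as an element $g\in G$. Then $g\in C_G(J)=H$, and $Jg\inv$ fixes $1$ and centralizes $T$. So $J=g$ is an automorphism of $Q$, which is false. We may therefore write
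\[
T\leq G<G\langle J\rangle\leq\Aut(T)\,.
\]
Since $T$ is transitive, $t\in T$ for every involution $x\in Q$, and $C_T(J)=T\cap H$ has index $|Q|$ in $T$. Since $H$ is maximal, $C_T(J)$ is self-normalizing in $T$. We will repeatedly use the following consequence of Lemma \ref{lem:fix}(ii).
\begin{equation}\label{eqn:fusion}
\text{If $u,v\in C_T(J)$ are conjugate in $T$, then $v=u^h$ and $Jv=(Ju)^h$ for some $h\in H$.}
\end{equation}

\begin{lemma}\label{lem:altspor}
$T$ is not an alternating group, a sporadic group or the Tits group.
\end{lemma}

\begin{proof}
Let $T=A_n$. Then $n\geq7$ because $|Q|\geq2500$, so $J$ is an odd involution in $S_n$. If $J=(12)$, take $u=(12)(34)$ and $v=(34)(56)$. If $J=(12)(34)\cdots$, take $u=(12)(34)$ and $v=(13)(24)$. In both cases $Ju$ and $Jv$ move different numbers of points, contrary to \eqref{eqn:fusion}.

The remaining data are from \cite{Atlas}. The Tits group has no outer automorphism of order $2$. If $T$ is sporadic, then $|\Out(T)|=2$ and $G=T$, so $H$ is a maximal subgroup of $T$ which is the centralizer of an outer involution. There is no such subgroup in $M_{12}$ or $HN$, and the other possibilities are listed below. The last two columns count conjugacy classes of elements of order $k$.
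\[
\begin{array}{llccc}
T&H&k&\text{in }T&\text{in }H,\text{ at least}\\ \hline
M_{22}&2^3{:}L_3(2)&2&1&2\\
J_2&L_3(2){:}2&8&1&2\\
J_3&L_2(17)&8&1&2\\
HS&S_8&2&2&4\\
McL&M_{11}&8&1&2\\
Suz&J_2{:}2\ \text{ or }\ M_{12}{:}2&2&2&3\\
He&3{\cdot}S_7&2&2&3\\
O'N&J_1&5&1&2\\
Fi_{22}&O_8^+(2){:}S_3&2&3&4\\
Fi_{24}'&Fi_{23}\ \text{ or }\ 2^2{\cdot}U_6(2){:}S_3&2&2&3
\end{array}
\]
In every row two classes of $H$ fuse in $T$, contrary to \eqref{eqn:fusion}.
\end{proof}

\section{Groups of Lie type}\label{sec:lie}

By the classification of finite simple groups, we may now write $T=O^{p'}(\bG_\sigma)$, where $\bG$ is a simple algebraic group of adjoint type in characteristic $p$ and $\sigma$ is a Steinberg endomorphism. Here $Sp_4(2)'$, $G_2(2)'$ and ${}^2G_2(3)'$ are regarded as $A_6$, $PSU_3(3)$ and $PSL_2(8)$. Since $|\Out(T)|$ is even, $T$ is not a Suzuki or Ree group. We write $q$ for the order of a long root subgroup, and use $\eps=\pm$ to distinguish untwisted from twisted groups.

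An automorphism of $T$ is called \emph{algebraic} if it is induced by an automorphism of the algebraic group $\bG$. These are the inner-diagonal and graph automorphisms in the terminology of \cite{GLS}. Let $\Aut_1(\bG)$ be the group of abstract automorphisms of $\bG$ generated by the bijective endomorphisms of $\bG$.

\begin{proposition}[\cite{GLS}, 2.5.4, 2.5.7 and 4.9.1]\label{prp:GLS}\leavevmode
\begin{enumerate}
\item[(i)] Every automorphism of $T$ is induced by an element of $\Aut_1(\bG)$ commuting with $\sigma$.
\item[(ii)] The centralizer of $T$ in $\Aut_1(\bG)$ is $\langle\sigma\rangle$. This is also true for the solvable group $PSL_2(3)$.
\item[(iii)] An involution of $\Aut(T)$ which is not algebraic is conjugate to a standard field or graph-field automorphism.
\end{enumerate}
\end{proposition}

We begin with two observations. First, for odd $q_0$ the group $PGL_2(q_0)$ has involutions both inside and outside its characteristic subgroup $PSL_2(q_0)$. Hence \eqref{eqn:fusion} shows:
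\begin{equation}\label{eqn:pgl}
\text{if $T$ has one class of involutions, then $C_T(J)\not\cong PGL_2(q_0)$ for $q_0$ odd.}
\end{equation}

Second, suppose that $J$ centralizes an element $u\neq1$ of a long root subgroup $U$. Then $P=N_T(U)$ is parabolic and $O^{p'}(P)\leq C_T(u)\leq P$. Apply Lemma \ref{lem:comp} with $X=\langle u\rangle$ and $B=O_p(P)$. It gives:
\begin{equation}\label{eqn:levi}
\text{$J$ centralizes each $J$-invariant quasisimple factor of $O^{p'}(P)/O_p(P)$.}
\end{equation}
The Dynkin diagram of this Levi factor consists of the nodes which are not joined to the extending node of the diagram of $\bG$.

\begin{lemma}\label{lem:field}
Either $J$ is algebraic, or $T=G_2(q)$ with $p=3$.
\end{lemma}

\begin{proof}
Suppose not. We may take $J$ to be a standard field or graph-field automorphism, normalizing the standard Sylow $p$-subgroup $S$.

Assume first that $J$ preserves root lengths. Then $q=q_0^2$, and $J$ acts on the highest root subgroup $U$ with $|C_U(J)|=q_0$. Unless $T$ is $PSL_2(q)$ or $PSL_3(q)$, the diagram of the Levi factor in \eqref{eqn:levi} is nonempty and yields a $J$-invariant factor. This factor is quasisimple since $q\geq4$, and $J$ induces a field or graph-field automorphism on it. This contradicts \eqref{eqn:levi}.

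Let $T=PSL_2(q)$. If $q$ is odd, then $C_T(J)\cong PGL_2(q_0)$, contrary to \eqref{eqn:pgl}. If $q$ is even, choose $g\in S$ with $[J,g]\neq1$. Then $x=1^g$ is an involution with $t=[J,g]\in S$. Since $r$ centralizes $C_S(J)$, it lies in $S\langle J\rangle\cap G=S$. So $r$ is conjugate to $t\in H$, contrary to Lemma \ref{lem:inv}(i).

Let $T=PSL_3(q)$, and let $Y$ be the image in $T$ of $\{\diag(\lambda,\lambda^{-2},\lambda)\}$. This is a $J$-invariant cyclic group of order $(q-1)/(3,q-1)$. If $X=C_Y(J)\neq1$, then $C_G(X)$ has a $J$-invariant component $SL_2(q)$ containing $U$, contrary to Lemma \ref{lem:comp}. So $C_Y(J)=1$, which means that $q$ is even and $Y=[Y,J]$. Also $q>4$, because $|Q|$ is $120$ or $280$ when $q=4$. Thus $Y\neq1$ and $[S,Y]=S$. Choose $g\in U=Z(S)$ with $[J,g]\neq1$, and let $x=1^g$, so that $t=[J,g]\in U$. Then $SY\leq C=C_G(t)$. The normal subgroup $[C,J]$ of $C$ contains $Y$, and therefore contains $S$. By Lemma \ref{lem:inv}(iii), $r\in C_{\Aut(T)}(S)=U$. Again $r$ is conjugate to $t$, a contradiction.

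Finally, assume that $J$ interchanges root lengths. Then $q$ is an odd power of $2$, and $T$ is $Sp_4(q)$ or $F_4(q)$. Since $\Out(T)$ is cyclic and $J\notin G$, the index $|G:T|$ is odd.

If $T=Sp_4(q)$, then $C_T(J)=Sz(q)$. An element $u\in Sz(q)$ of order $4$ is conjugate to $u\inv$ in $T$ \cite{Gow}, but not in $Sz(q)$ \cite{Suzuki}. As $|H:C_T(J)|$ is odd, it is not conjugate to $u\inv$ in $H$ either. This contradicts \eqref{eqn:fusion}.

If $T=F_4(q)$, then $Z(S)$ is the product of two root subgroups interchanged by $J$. Let $u=u_1u_1^J$, where $u_1\neq1$ lies in one of them. Then $C_T(u)/O_2(C_T(u))\cong Sp_4(q)$ \cite{Shinoda}, and $J$ acts on this group by interchanging root lengths. So $J$ does not centralize the component $Sp_4(q)'$, contrary to Lemma \ref{lem:comp}.
\end{proof}

\begin{lemma}\label{lem:even}
The characteristic $p$ is odd.
\end{lemma}

\begin{proof}
Let $p=2$. The index of $T$ in $\bG_\sigma$ is odd. So $J$ is a graph automorphism, and $T$ is $PSL_n^\eps(q)$ with $n\geq3$, $\Omega_{2m}^\eps(q)$ with $m\geq4$, or $E_6^\eps(q)$. Now $J$ normalizes a Sylow $2$-subgroup of $T$, whose center is a long root subgroup, so \eqref{eqn:levi} applies. For $E_6^\eps(q)$, and for $PSL_n^\eps(q)$ with $n\geq5$, the Levi factor has type $SL_6^\eps(q)$, respectively $SL_{n-2}^\eps(q)$, and $J$ induces a graph automorphism on it. This contradicts \eqref{eqn:levi} unless $T=PSU_5(2)$.

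Let $T=PSL_n^\eps(q)$ with $n=3$, or $T=PSU_5(2)$ and $n=5$. Then $C_T(J)$ is a natural subgroup $Sp_{n-1}(q)$ of $SL_{n-1}^\eps(q)$ \cite[\S19]{AS}. It has trivial center, and it is centralized by the image of $\{\diag(\lambda,\dots,\lambda,\lambda^{1-n})\}$, a group of order $(q-\eps)/(n,q-\eps)$. Since $C_T(J)$ is self-normalizing, this order is $1$. So $T$ is $PSL_3(2)$ or $PSL_3(4)$, and $|Q|$ is $28$ or $336$, a contradiction.

Since $PSL_4^\eps(q)\cong\Omega_6^\eps(q)$, we are left with $T=\Omega(V)$ and $\dim V=2m\geq6$. Conjugating by triality if necessary, we may assume $J\in O(V)\setminus\Omega(V)$. The group $G/T$ centralizes the image of $J$ in $\Out(T)$, so $G$ consists of semisimilarities of $V$, taken modulo scalars. The subspace $[V,J]$ has odd dimension, and the bilinear form vanishes on it. Its singular vectors form an $H$-invariant subspace $V_0$ of codimension at most $1$. If $V_0\neq0$, then $H$ is the stabilizer of $V_0$, by maximality. Then $H$ contains a parabolic subgroup of $T$ and $|Q|$ is odd, which is false.

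Hence $J$ is the transvection $\tau_1$ in a vector $v_1$ of norm $1$. Extend $v_1$ to linearly independent, pairwise orthogonal vectors $v_1,v_2,v_3$ of norm $1$, with transvections $\tau_1,\tau_2,\tau_3$. The elements $u=\tau_1\tau_2$ and $v=\tau_2\tau_3$ of $C_T(J)$ are conjugate in $O(V)$ by Witt's theorem. They are conjugate in $T$ because $\tau_1$ centralizes $u$. But $\dim[V,Ju]=1$ and $\dim[V,Jv]=3$, contrary to \eqref{eqn:fusion}.
\end{proof}

From now on we fix an involution $x\in Q$, with $r$ and $t$ as usual.

\begin{lemma}\label{lem:small}
$\bG$ is not of type $A_1$ or $A_2$.
\end{lemma}

\begin{proof}
If $T=PSL_3^\eps(q)$, then $|\bG_\sigma:T|$ is odd, so $J$ is a graph automorphism. Then $C_T(J)\cong SO_3(q)\cong PGL_2(q)$, contrary to \eqref{eqn:pgl}.

Let $T=PSL_2(q)$, where $q=p^f\equiv\delta\pmod4$ and $\delta=\pm1$. Then $J\in PGL_2(q)\setminus T$, and $C_T(J)$ is dihedral of order $q+\delta$, with $(q+\delta)/2$ involutions. Since $|Q|=q(q-\delta)/2\geq2500$, we have $q>25$. Let $Z$ be the cyclic subgroup of $PGL_2(q)$ of order $q-\delta$ containing $t$. It is inverted by $J$. By Lemma \ref{lem:inv}(iii), $r$ centralizes $[Z\cap T,J]$, which has order $(q-\delta)/4$.

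The group $C_{\Aut(T)}(t)/Z$ acts faithfully on $Z$ by the maps $z\mapsto z^{\pm p^i}$ with $0\leq i<f$. If $r\notin Z$, then $r$ or $r\inv$ induces a nontrivial such map with $i\leq f/2$. This gives $(q-\delta)/4\leq\sqrt q+1$, contrary to $q>25$. So $r\in Z$, and $r\inv=r^J=rt$ shows that $r$ has order $4$. Therefore $|r^T|=q(q+\delta)$.

By Lemma \ref{lem:inv}(i), the map $r'\mapsto[J,r']$ sends $r^T$ into the set of involutions of $C_T(J)$. Each of its fibers lies in a single coset of $C_T(J)$. Hence $q(q+\delta)\leq(q+\delta)^2/2$, which is absurd.
\end{proof}

Let $\bC=C_{\bG}(t)^\circ$, $\bK=[\bC,\bC]$ and $K=O^{p'}(\bK_\sigma)=O^{p'}(C_T(t))$. The group $K$ is a central product of groups of Lie type $K_i$, one for each $\sigma$-orbit on the simple factors of $\bK$. Each $K_i$ is quasisimple or isomorphic to $SL_2(3)$ or $PSL_2(3)$. By Borel--de Siebenthal theory (see \cite[\S\S4.1--4.5]{GLS}), there are two possibilities. Either $\bC=\bK$ and $Z(\bC)=\langle t\rangle$, or $\bC$ is a Levi subgroup of a maximal parabolic subgroup with abelian unipotent radical, and $\bZ=Z(\bC)$ is a one-dimensional torus. In the second case $\bG$, $\bK$ and the $\bK$-module $M$ afforded by the unipotent radical are as follows, where $V_n$ denotes the natural module of $SL_n$.
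\[
\begin{array}{c|ccccccc}
\bG&A_{a+b-1}&B_n&C_n&D_n&D_n&E_6&E_7\\ \hline
\bK&A_{a-1}A_{b-1}&B_{n-1}&A_{n-1}&D_{n-1}&A_{n-1}&D_5&E_6\\
M&V_a\otimes V_b^*&\text{natural}&S^2V_n&\text{natural}&\Lambda^2V_n&\dim16&\dim27
\end{array}
\]

\begin{lemma}\label{lem:orth}
We have $T=P\Omega(V)$ with $\dim V\geq5$, and $J$ is induced by a similarity of $V$. There is a nondegenerate $2$-dimensional subspace $W$ such that $t$ is induced by $-1_W\oplus1_{W^\perp}$, and $r$ is induced by an element of $O(W)\times1_{W^\perp}$.
\end{lemma}

\begin{proof}
We first show that $r$ centralizes $K$. By Lemma \ref{lem:inv}(iii), it centralizes a Sylow $p$-subgroup of $K$, and so it normalizes each $K_i$. By Lemma \ref{lem:inv}(ii), $[r,K_i]$ lies in an abelian normal subgroup of $K_i$. So $r$ centralizes $K_i$ if $K_i$ is quasisimple. Otherwise $\Aut(K_i)\cong S_4$. The image of $r$ in $S_4$ commutes with its $A_4$-conjugates, so it lies in $O_2(S_4)$. It also centralizes an element of order $3$, so it is trivial.

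Extend $r$ to an element of $\Aut_1(\bG)$ commuting with $\sigma$. This element fixes $t$ and preserves each $\sigma$-orbit of simple factors of $\bK$. By Proposition \ref{prp:GLS}(ii), applied to one factor in the orbit, it agrees on each orbit with a power of $\sigma$. Multiplying by a power of $\sigma$, we make it trivial on one orbit. It is then an automorphism of the algebraic group $\bG$, and hence is trivial on every orbit. Thus $r$ is algebraic and centralizes $\bK$.

An algebraic automorphism centralizing $\bC$ centralizes a maximal torus, and so lies in $Z(\bC)$. If $\bC=\bK$, it follows that $r\in\langle t\rangle$, contrary to $r^J=rt$. Hence we are in one of the cases of the table. In particular $\bG\neq G_2$, so $J$ is algebraic by Lemma \ref{lem:field}.

Suppose that $M\not\cong M^*$. An algebraic automorphism fixing $t$ either centralizes or inverts $\bZ$. In the latter case it interchanges the two opposite unipotent radicals, so it twists $M$ into $M^*$ and induces a noninner automorphism of $\bK$. Therefore $r$ centralizes $\bZ$, and $r\in\bZ$. As $r^J\neq r$, the involution $J$ inverts $\bZ$ and is noninner on $\bK$.

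If $J$ preserves each $\sigma$-orbit of factors of $\bK$, then it is noninner on an orbit which consists of two factors or of one factor of rank at least $2$. The corresponding $K_i$ is a $J$-invariant component of $C_G(t)$. By Proposition \ref{prp:GLS}(ii), $J$ does not centralize it, contrary to Lemma \ref{lem:comp}.

So $J$ interchanges two $\sigma$-stable factors. Then $T=PSL_{2a}^\eps(q)$ with $a\geq3$, the groups $K_1,K_2\cong SL_a^\eps(q)$ act on the two eigenspaces of a lift of $t$, and $r$ is the image of $\diag(\nu I_a,I_a)$ with $\nu\neq1$. Here we use an orthonormal basis if $\eps=-$. Conjugating $r$ by a monomial element of $T$, we obtain a diagonal element which is nonscalar on both eigenspaces. It acts on $K/Z(K)\cong PSL_a^\eps(q)\times PSL_a^\eps(q)$ as $(\alpha,\beta)$ with $\alpha\neq1\neq\beta$. By Lemma \ref{lem:inv}(i) and \eqref{eqn:comm}, $(\beta\inv\alpha^g)^2=1$ for all $g\in PSL_a^\eps(q)$. This contradicts Lemma \ref{lem:prod}.

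Thus $M\cong M^*$. By Lemma \ref{lem:small}, this leaves the two cases marked ``natural'', together with $A_3$ for $a=b=2$, $C_2$, and $D_4$ for $\bK=A_3$. The last three become ``natural'' under $A_3=D_3$, $C_2=B_2$ and triality. So $\bG$ is an orthogonal group, and $t$ is induced by an involution with a $2$-dimensional $(-1)$-eigenspace. In type $D_4$, triality permutes three classes of such involutions; since $\sigma$, $J$ and $r$ fix $t$, they preserve our choice of natural module. Hence $T=P\Omega(V)$, and $J$ and $r$ are induced by similarities. Finally, $r$ centralizes $t$ and $\bK$. So it preserves $W$ and is a scalar on $W^\perp$, and we may take this scalar to be $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Keep the notation of Lemma \ref{lem:orth}, regard $r$ as an element of $O(W)\times1$, and let $(\cdot,\cdot)$ be the bilinear form on $V$. The group $O(W^\perp)$ centralizes $r$ and contains reflections of both spinor norms. Hence every $O(V)$-conjugate of $r$ is a $T$-conjugate. By Witt's theorem, every subspace isometric to $W$ supports such a conjugate.

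Let $j$ be a similarity inducing $J$, with multiplier $\mu$. Then $j^2=c$ is a scalar and $c^2=\mu^2$. There are three cases.

Suppose first that $c=\mu$ is a square. We may rescale $j$ to be an isometry of order $2$. One of its eigenspaces is nondegenerate of dimension at least $3$, so it contains a subspace isometric to $W$. A conjugate of $r$ supported on this subspace commutes with $J$, contrary to Lemma \ref{lem:inv}(i).

Suppose next that $c=\mu$ is a nonsquare. Then $V$ is a vector space of dimension at least $3$ over $\mathbb F_q(j)=\mathbb F_{q^2}$. Since $(uj,v)=(u,vj)$, we have $(u,v)=\tr b(u,v)$ for a nondegenerate symmetric $\mathbb F_{q^2}$-bilinear form $b$. There are $b$-orthogonal vectors $e_1,e_2$ for which $b(e_1,e_1)$ and $b(e_2,e_2)$ are any prescribed elements of $\mathbb F_q^*$. Choose them so that $W'=\mathbb F_qe_1+\mathbb F_qe_2$ is isometric to $W$. As $\tr j=0$, we have $W'\perp W'j$. Let $r'$ be a conjugate of $r$ supported on $W'$. Then $[j,r']$ acts as $r'$ on $W'$, and trivially on $(W'+W'j)^\perp\neq0$. By Lemma \ref{lem:inv}(i) its square is a scalar, so $r^2=1$. Since $r\notin\langle t\rangle$, it follows that $r$ is the reflection $\tau_v$ in some vector $v$.

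Choose $u\in V$ with $b(u,u)=\frac12(v,v)+j$. Then $(u,u)=(v,v)$, so $\tau_u$ is conjugate to $r$. Moreover, $u$ and $uj$ are linearly independent over $\mathbb F_q$, and $(u,uj)=2c\neq0$. So $\tau_u$ and $\tau_{uj}$ do not commute. The map $[j,\tau_u]=\tau_{uj}\tau_u$ fixes a nonzero vector, so its square is not a scalar. This contradicts Lemma \ref{lem:inv}(i).

Suppose finally that $c=-\mu$. Over the algebraic closure, $j$ has two complementary totally singular eigenspaces, so $\dim V$ is even. Since $J$ centralizes $t$, the map $j$ preserves $W^\perp$, and its restriction is a nonscalar element of the connected similarity group of $W^\perp$. Hence $J$ normalizes each factor $K_i$ of $K\cong\Omega(W^\perp)$, but does not centralize $K$. By Lemma \ref{lem:comp}, some $K_i$ is solvable. This forces $\dim V=6$ and $q=3$. Then $T\cong PSL_4^\eps(3)$, and the centralizer of $j$ yields a subgroup $SL_3^\eps(3)$ of $C_T(J)$. Its index in $T$ is $1080$ or $540$, contrary to $|Q|\geq2500$.

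All cases are impossible, so there is no counterexample $Q$.
\end{proof}

\section{The associator subloop}

We now drop the standing assumption on $Q$. To pass from simple loops to arbitrary ones, we show that nonabelian minimal normal subloops do not meet the associator subloop.

\begin{lemma}\label{lem:nuclear}
Let $Q$ be a finite automorphic loop, and let $S$ be a normal subloop which is a direct product of nonabelian simple groups. Then $S\cap A(Q)=1$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of the action of $G$ on $Q/S$, let $K_0$ be the kernel of the action of $K$ on $S$, and let $U=\langle R_s,L_s\mid s\in S\rangle\leq K$. The group induced by $K$ on $S$ contains $\Mlt(S)\cong S\times S$ as a normal subgroup with trivial centralizer. So it has no nontrivial abelian normal subgroup. Since $K$ is normal in $G$, the same holds for the group induced on every coset of $S$, and hence for $K$ itself. In particular, $Z(K_0)=1$.

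By Lemma \ref{lem:fix}(i), $U$ centralizes $K_0$. So $U\cap K_0=1$, and $U$ acts faithfully on $S$. Consequently $R(S)=\{R_s\mid s\in S\}$ and $L(S)=\{L_s\mid s\in S\}$ are commuting subgroups isomorphic to $S$, and each is regular on every coset of $S$. A permutation of a coset which centralizes both is trivial, because $Z(S)=1$. Hence $K_0=1$.

For $y\in Q$ and $s,s'\in S$ we have $(ys')s=y(s's)$, because $R_{s'}R_s=R_{s's}$. So the elements $L_yR_sL_y\inv$ and $R_s$ of $K$ agree on $S$, and therefore are equal. Thus every $L_y$ centralizes $R(S)$, and by symmetry every $R_y$ centralizes $L(S)$. Since $H$ normalizes $R(S)$ and $L(S)$, both are normal in $G$, and so are their centralizers. It follows that the normal subgroup $D=C_G(U)$ contains $[L_y,R_z]$ for all $y,z\in Q$.

The orbit $N=1^D$ is a normal subloop, and $D$ acts trivially on $Q/N$. So $Q/N$ is associative, and $A(Q)\leq N$. If $d\in D$ and $1^d\in S$, then $d$ preserves $S$ and centralizes $\Mlt(S)$, whence $1^d=1$. Therefore $S\cap N=1$.
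\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:assoc}]
We use induction on $|Q|$. If $A(Q)\neq1$, choose a minimal normal subloop $S$ of $Q$ inside $A(Q)$. By Proposition \ref{prp:known}(iv) and Theorem \ref{thm:main}, $S$ is a direct product of isomorphic simple groups. By Lemma \ref{lem:nuclear}, $S$ is abelian. Since $A(Q)/S=A(Q/S)$ is solvable by induction, so is $A(Q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lagrange}]
If $Q$ is simple, then it is a group and all three statements are classical. Otherwise let $N$ be a proper nontrivial normal subloop, and apply induction to $N$ and $Q/N$. Part (i) follows from $|S|=|S\cap N|\,|SN/N|$ for a subloop $S$; this is the standard reduction, as in \cite{CKRV}. For (ii), an element of order $p$ in $Q/N$ lifts to an element generating a cyclic group of order divisible by $p$. Part (iii) holds because its hypothesis passes to $N$ and $Q/N$.
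\end{proof}

\section{Final remarks}

Theorem \ref{thm:main} extends to locally finite loops. Suppose that $Q$ is a simple, locally finite automorphic loop with an associator $a\neq1$. Then $Q$ equals its derived subloop $Q'$, so $a\in E'$ for some finite subloop $E$. Also, $Q$ is the normal closure of $a$. So there is a finite subloop $F$ such that $a\in A(F)$ and the normal closure $N$ of $a$ in $F$ contains $E$. The subloop $N'$ is characteristic in $N$, hence normal in $F$, and it contains $a$. Thus $N'=N\neq1$. But $N\leq A(F)$ is solvable by Theorem \ref{thm:assoc}, a contradiction.

Our methods do not reach infinite loops in general. Nor do they decide whether the existence part of Sylow's theorem can be added to Corollary \ref{cor:lagrange}. We leave both questions open.

\begin{problem}
Is there an infinite simple automorphic loop which is not a group? Does every finite automorphic loop have a Sylow $p$-subloop for each prime $p$?
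\end{problem}

\begin{thebibliography}{99}

\bibitem{Albert}
A. A. Albert, Quasigroups. I, \emph{Trans. Amer. Math. Soc.} \textbf{54} (1943), 507--519.

\bibitem{AS}
M. Aschbacher and G. M. Seitz, Involutions in Chevalley groups over fields of even order, \emph{Nagoya Math. J.} \textbf{63} (1976), 1--91.

\bibitem{Bruck}
R. H. Bruck, \emph{A Survey of Binary Systems}, Springer, 1971.

\bibitem{BP}
R. H. Bruck and L. J. Paige, Loops whose inner mappings are automorphisms, \emph{Ann. of Math.} (2) \textbf{63} (1956), 308--323.

\bibitem{CKRV}
O. Chein, M. K. Kinyon, A. Rajah and P. Vojt\v{e}chovsk\'y, Loops and the Lagrange property, \emph{Results Math.} \textbf{43} (2003), 74--78.

\bibitem{Atlas}
J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of Finite Groups}, Oxford University Press, 1985.

\bibitem{GLS}
D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Math. Surveys Monogr. \textbf{40.3}, Amer. Math. Soc., 1998.

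\bibitem{Gow}
R. Gow, Products of two involutions in classical groups of characteristic $2$, \emph{J. Algebra} \textbf{71} (1981), 583--591.

\bibitem{GKN}
A. Grishkov, M. Kinyon and G. P. Nagy, Solvability of commutative automorphic loops, \emph{Proc. Amer. Math. Soc.} \textbf{142} (2014), 3029--3037; arXiv:1111.7138.

\bibitem{JKV}
P. Jedli\v{c}ka, M. Kinyon and P. Vojt\v{e}chovsk\'y, The structure of commutative automorphic loops, \emph{Trans. Amer. Math. Soc.} \textbf{363} (2011), 365--384.

\bibitem{JKNV}
K. W. Johnson, M. K. Kinyon, G. P. Nagy and P. Vojt\v{e}chovsk\'y, Searching for small simple automorphic loops, \emph{LMS J. Comput. Math.} \textbf{14} (2011), 200--213.

\bibitem{KKPV}
M. K. Kinyon, K. Kunen, J. D. Phillips and P. Vojt\v{e}chovsk\'y, The structure of automorphic loops, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 8901--8927; arXiv:1210.1642.

\bibitem{KS}
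H. Kurzweil and B. Stellmacher, \emph{The Theory of Finite Groups}, Springer, 2004.

\bibitem{Shinoda}
K. Shinoda, The conjugacy classes of Chevalley groups of type $(F_4)$ over finite fields of characteristic $2$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} \textbf{21} (1974), 133--159.

\bibitem{Suzuki}
M. Suzuki, On a class of doubly transitive groups, \emph{Ann. of Math.} (2) \textbf{75} (1962), 105--145.

\bibitem{Voj}
P. Vojt\v{e}chovsk\'y, Three lectures on automorphic loops, \emph{Quasigroups Related Systems} \textbf{23} (2015), 129--163; arXiv:1509.05469.

\end{thebibliography}

\end{document}
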